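\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}
\usepackage{url}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\local}{\mathsf{LOCAL}}
\newcommand{\out}{\operatorname{Out}}

\title[Linial's quadratic bound is not optimal]{Linial's quadratic bound\\ for local colouring is not optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A deterministic distributed algorithm can colour every graph with $n$ vertices and maximum degree~$\Delta$ with $O(\Delta^2/2^{\sqrt{\log\Delta}})$ colours in $\log^*n+O(1)$ rounds. This improves the bound $O(\Delta^2)$ that Linial obtained in~1987. More generally, $O(T)$ rounds on top of Linial's algorithm save a factor $2^{\Omega(\sqrt{\log\Delta\log T})}$ in the number of colours, for $2\leq T\leq\Delta^{1/10}$.
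\end{abstract}

\maketitle

\section{Introduction}

Consider a graph with $n$ vertices in which all degrees are at most~$\Delta$. A $q$-colouring is a map from the vertices into a set of size~$q$ that takes different values on adjacent vertices. In the $\local$ model of distributed computing, each vertex is a processor that knows $n$ and~$\Delta$ as well as its identifier, which is a unique string of $O(\log n)$ bits. In each round, all vertices send messages to their neighbours. After the last round, every vertex must name its own colour. All algorithms in this paper are deterministic, and logarithms have base two. A theorem of N.~Linial from~1987 (see~\cite{linial}) states that an $O(\Delta^2)$-colouring can be computed in $\log^*n+O(1)$ rounds. Linial also showed that $\Omega(\log^*n)$ rounds are necessary, even on cycles.

One can trade rounds for colours. A line of work that includes~\cite{barenboim,beg,fhk} has recently led M.~Fuchs and F.~Kuhn~\cite{fuchs-kuhn} to a $(\Delta+1)$-colouring in $O(\sqrt\Delta+\log^*n)$ rounds. For larger palettes, Y.~Maus~\cite{maus} obtains $O(\Delta^{2-\varepsilon})$ colours in $O(\Delta^{\varepsilon/2}+\log^*n)$ rounds. In these results, $T$ additional rounds save a factor of order~$T^2$. A bounded number of additional rounds will thus only affect the constant in Linial's bound.

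There has been some evidence that the quadratic bound is a true barrier. Following work of M.~Szegedy and S.~Vishwanathan~\cite{szegedy-vishwanathan} and of Kuhn and R.~Wattenhofer~\cite{kuhn-wattenhofer}, it was shown by Kuhn~\cite{kuhn-weak} that a single round cannot reduce a colouring with many colours to one with $o(\Delta^2)$ colours. D.~Hefetz, Kuhn, Maus and A.~Steger~\cite{hkms} have studied several rounds in a weaker model, where a vertex cannot tell how many neighbours have sent the same message. In that model, a reduction to $O(\Delta^{2-\varepsilon})$ colours takes $\Omega(\Delta^{\varepsilon/3})$ rounds. For the $\local$ model itself, it has been open whether a bounded number of rounds can get below $\Omega(\Delta^2)$ colours. This is a basic case of the question how the complexity of colouring depends on~$\Delta$, which heads J.~Suomela's list of open problems~\cite{suomela} (see~\cite{barenboim-elkin} for background).

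We give a positive answer: For large~$\Delta$, seventeen rounds suffice to turn any $\Delta^3$-colouring into one with $\Delta^2/2^{0.7\sqrt{\log\Delta}}$ colours. With a larger but still bounded number of rounds, one can replace $0.7$ by any constant. The same algorithm finds $O(\Delta^{2-\varepsilon})$ colours in $O(\Delta^{O(\varepsilon^2)})+\log^*n$ rounds when $\varepsilon>0$ is small. So the lower bound from~\cite{hkms} does not extend to the $\local$ model. We do not reach $\Delta^{2-\varepsilon}$ colours in $O(\log^*n)$ rounds for any fixed~$\varepsilon>0$, and it remains open whether this is possible.

Our construction has a parallel in an argument of A.~Freund~\cite{freund} from the theory of better quasi orders. He replaces an inequality in a lexicographic order by the position of the first difference and the entry at this position, which belong to much smaller orders. In distributed computing, the same pair of data is used by R.~Cole and U.~Vishkin~\cite{cole-vishkin} to shorten the names of colours. We use it to shorten the time for which a vertex must wait. Assume that the vertices are ranked by sequences of length~$k$ with entries below~$b$. If each vertex waits for its neighbours of lower rank, we spend $b^k$ rounds. Instead, we write the palette as a product with one factor for each position. In the factor for position~$s$, the delay of a vertex depends on entry~$s$ of its rank only, so that $O(b)$ rounds suffice. Two neighbours will then act in the correct order in the factor that belongs to their first difference. The other factors are arranged so that the order does no harm.

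Several ingredients are known. Polynomials are used as in Linial's algorithm, which builds on a construction of P.~Erd\H{o}s, P.~Frankl and Z.~F\"uredi~\cite{eff}. The ranks are computed by one step of Kuhn's algorithm for defective colourings~\cite{kuhn-weak}. The method of narrowing down the palette in stages, while one keeps track of the expected number of conflicts, appears in~\cite{ghaffari-kuhn,kuhn-recursive}. Finally, it is a standard device in communication complexity to compare two strings by testing their prefixes for equality. Apart from Linial's theorem, we prove everything that we need.

\section{Colour reduction via first differences}

For distinct sequences $\alpha=\langle\alpha_0,\ldots,\alpha_{l-1}\rangle$ and $\beta$ of the same length, we follow~\cite{freund} and write $j(\alpha,\beta)$ for the least index~$j$ with $\alpha_j\neq\beta_j$. When the entries are natural numbers, $\beta\prec\alpha$ means that $\beta_j<\alpha_j$ holds for this index. The vertices in our algorithm will commit to their colours piece by piece, according to a plan of the following kind.

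\begin{definition}
A \emph{schedule} of length~$l$ on a finite set~$C$ is an injective map~$\sigma$ that sends each $c\in C$ to a sequence $\sigma(c)=\langle\sigma_0(c),\ldots,\sigma_{l-1}(c)\rangle$. Given two schedules $\sigma$ and~$\tau$ of the same length on~$C$, we call $S\subseteq C$ a \emph{trap} for $(\sigma,\tau)$ if we have
\begin{equation*}
j\big(\sigma(c),\sigma(c')\big)\leq j\big(\tau(c),\tau(c')\big)\quad\text{for all distinct $c,c'\in S$.}
\end{equation*}
For $D\subseteq C$, let $N_{\sigma,\tau}(D)$ be the maximal size of a trap $S\subseteq D$. We abbreviate $N(\sigma,\tau):=N_{\sigma,\tau}(C)$.
\end{definition}

Think of a vertex that announces one entry of $\sigma(c)$ per round. If $c$ is known to lie in a given trap, then a neighbour can produce the entries of $\tau(c)$ at the same pace, and will end up with the same colour. Note that singletons are traps, so that $N_{\sigma,\tau}(D)=0$ holds for $D=\emptyset$ only.

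When $\sigma$ and $\tau$ are clear from the context, we say that $D\subseteq C$ is \emph{$t$-uniform} if $\sigma_i$ and $\tau_i$ are constant on~$D$ for all $i<t$. The size of traps obeys a simple recursion.

\begin{lemma}\label{lem:rec}
If $D$ is $t$-uniform for some $t<l$, we have
\begin{equation*}
N_{\sigma,\tau}(D)=\sum_a\max_{a'}N_{\sigma,\tau}(D_{a,a'})\quad\text{with}\quad D_{a,a'}:=\{c\in D\,|\,\sigma_t(c)=a,\ \tau_t(c)=a'\},
\end{equation*}
where $a$ and $a'$ run through the values that $\sigma_t$ and $\tau_t$ take on~$C$.
\end{lemma}
\begin{proof}
Consider a trap $S\subseteq D$. If distinct $c,c'\in S$ satisfy $\sigma_t(c)=\sigma_t(c')$, we get $t<j(\sigma(c),\sigma(c'))\leq j(\tau(c),\tau(c'))$ and hence $\tau_t(c)=\tau_t(c')$. So for each~$a$, the trap $\{c\in S\,|\,\sigma_t(c)=a\}$ is contained in a single set~$D_{a,a'}$. This bounds the left side by the right. Conversely, pick one trap $S_a\subseteq D_{a,a'}$ for each~$a$, where $a'$ may depend on~$a$. If $c$ and $c'$ come from different sets~$S_a$, we have $j(\sigma(c),\sigma(c'))=t\leq j(\tau(c),\tau(c'))$. Thus the disjoint union of the~$S_a$ is a trap.
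\end{proof}

The next lemma reduces our task to the construction of schedules with small traps.

\begin{lemma}\label{lem:alg}
Assume that each vertex~$u$ has a schedule $\sigma^u$ of length~$l\geq1$ on a common set~$C$, as well as a set $\out(u)$ of neighbours with
\begin{equation*}
\sum_{v\in\out(u)}N(\sigma^u,\sigma^v)<|C|.
\end{equation*}
Also assume that we have $v\in\out(u)$ or $u\in\out(v)$ for every edge~$uv$. If each vertex knows the schedules of its neighbours, then a colouring with values in~$C$ can be computed in $l-1$ rounds.
\end{lemma}
\begin{proof}
Each vertex~$u$ successively chooses values $a^u_0,\ldots,a^u_{l-1}$. After each choice but the last, it sends the chosen value to its neighbours. Let $C^u_t$ consist of all $c\in C$ with $\sigma^u_i(c)=a^u_i$ for every $i<t$. Writing $N_{u,v}$ for $N_{\sigma^u,\sigma^v}$, we will maintain
\begin{equation}\label{eq:inv}\tag{$\star$}
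\sum_{v\in\out(u)}N_{u,v}(C^u_t\cap C^v_t)<|C^u_t|.
\end{equation}
For $t=0$ this holds by assumption. Suppose that it holds for some~$t<l$. The set $D^v:=C^u_t\cap C^v_t$ is known to~$u$, and it is $t$-uniform with respect to $\sigma^u$ and~$\sigma^v$. By Lemma~\ref{lem:rec}, both sides of~(\ref{eq:inv}) can be written as sums over the values~$a$ of~$\sigma^u_t$. Hence there is a value~$a$ with
\begin{equation*}
\sum_{v\in\out(u)}\max_{a'}N_{u,v}(D^v_{a,a'})<\big|\{c\in C^u_t\,|\,\sigma^u_t(c)=a\}\big|.
\end{equation*}
Let $a^u_t$ be such a value. The right side is then equal to $|C^u_{t+1}|$. Whichever value $a'=a^v_t$ is chosen by~$v$ at the same time, we get $C^u_{t+1}\cap C^v_{t+1}=D^v_{a,a'}$. So~(\ref{eq:inv}) remains valid for~$t+1$.

The set $C^u_l$ is non-empty by~(\ref{eq:inv}). As $\sigma^u$ is injective, it has a single element, which we take as the colour of~$u$. Now the left side of~(\ref{eq:inv}) must vanish for $t=l$. This means that $C^u_l$ and $C^v_l$ are disjoint for all $v\in\out(u)$.
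\end{proof}

Our schedules will be assembled by means of two operations.

\begin{definition}
Given schedules $\sigma$ and $\sigma'$ of the same length on $C$ and~$C'$, their \emph{product} is the schedule on $C\times C'$ with $(\sigma\times\sigma')_t(c,c'):=(\sigma_t(c),\sigma'_t(c'))$. Now consider a schedule $\sigma:C\to Z_0\times\cdots\times Z_{l-1}$. For each $t<l$, let $\rho^t$ be a schedule on~$Z_t$, where all $\rho^t$ have the same length~$r$. The \emph{refinement} $\sigma[\rho]$ is the schedule of length~$lr$ that sends $c\in C$ to the concatenation of $\rho^0(\sigma_0(c)),\ldots,\rho^{l-1}(\sigma_{l-1}(c))$.
\end{definition}

These operations affect traps as follows.

\begin{lemma}\label{lem:calc}
For schedules of matching lengths, we have
\begin{enumerate}[label=(\alph*)]
\item $N(\sigma\times\sigma',\tau\times\tau')=N(\sigma,\tau)\cdot N(\sigma',\tau')$,
\item $N(\sigma[\rho],\tau[\pi])\leq N(\sigma,\tau)$,
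\item $N(\sigma[\rho],\sigma[\pi])\leq\prod_{t<l}N(\rho^t,\pi^t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We use downward induction on $t\leq l$ to show that
\begin{equation*}
N_{\sigma\times\sigma',\tau\times\tau'}(D\times D')=N_{\sigma,\tau}(D)\cdot N_{\sigma',\tau'}(D')
\end{equation*}
holds for all $t$-uniform $D\subseteq C$ and $D'\subseteq C'$. For $t=l$ this is clear, as both sets have at most one element. For $t<l$, Lemma~\ref{lem:rec} and the induction hypothesis show that the left side equals
\begin{equation*}
\sum_{a,e}\max_{a',e'}N_{\sigma,\tau}(D_{a,a'})\cdot N_{\sigma',\tau'}(D'_{e,e'}).
\end{equation*}
This expression factors into the two sums that Lemma~\ref{lem:rec} provides for the right side.

(b) For distinct $c,c'\in C$ and $t:=j(\sigma(c),\sigma(c'))$ we have
\begin{equation}\label{eq:ref}
j\big(\sigma[\rho](c),\sigma[\rho](c')\big)=t\cdot r+j\big(\rho^t(\sigma_t(c)),\rho^t(\sigma_t(c'))\big),
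\end{equation}
where the second summand is smaller than~$r$. The same applies to~$\tau[\pi]$. It follows that any trap for $(\sigma[\rho],\tau[\pi])$ is a trap for~$(\sigma,\tau)$.

(c) Let $S$ be a trap for $(\sigma[\rho],\sigma[\pi])$. Consider those $c\in S$ for which the first $t$ entries of $\sigma(c)$ have given values. Due to~(\ref{eq:ref}), the corresponding entries $\sigma_t(c)$ form a trap for~$(\rho^t,\pi^t)$. So an initial segment of length~$t$ can be continued in at most $N(\rho^t,\pi^t)$ ways. The claim follows since $\sigma$ is injective.
\end{proof}

We need two kinds of basic schedule. First, let $K$ be a finite field. Each polynomial~$P$ over~$K$ with $P(0)=0$ yields a schedule of length two on~$K^2$, namely,
\begin{equation*}
\lambda_P(x,y):=\langle y-P(x),x\rangle.
\end{equation*}
In the linear case $P(x)=hx$ with $h\in K$, we also write $\lambda_h$ for~$\lambda_P$. Secondly, for $e<b$ and a finite set~$Z$, let $\delta_e$ be the schedule of length~$b$ on~$Z$ such that $\delta_e(z)$ has entry~$z$ at position~$e$ and a fixed blank symbol at all other positions. When a schedule is refined, a blank is simply replaced by the appropriate number of blanks. This contributes a factor one in Lemma~\ref{lem:calc}(c).

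\begin{lemma}\label{lem:basic}
If $P$ and $Q$ are distinct polynomials of degree at most~$d$ that vanish at zero, we have $N(\lambda_P,\lambda_Q)\leq d\cdot|K|$. For $e'<e<b$ we have $N(\delta_e,\delta_{e'})\leq1$.
\end{lemma}
\begin{proof}
Consider the elements $(x,y)$ of a trap for which $y-P(x)$ has a given value. They must agree on $y-Q(x)$ and hence on $P(x)-Q(x)$. As the polynomial $P-Q$ is not constant, this leaves at most $d$ possibilities for~$x$, each of which determines~$y$. For the second claim, note that the first difference between distinct elements is at~$e$ under~$\delta_e$ and at~$e'$ under~$\delta_{e'}$.
\end{proof}

With the schedules $\lambda_P$ alone, the size of traps is about the square root of the number of colours. Lemma~\ref{lem:alg} then leads to Linial's quadratic bound. Our aim is to get below the square root in one direction of each edge.

From now on, fix a power of two $b\geq2$ and an even number $k\geq2$. Put $M:=b^k$ and note that $\sqrt M$ is a power of two. A \emph{rank} is a sequence in $\{0,\ldots,b-1\}^k$. Let $F\subseteq K$ be fields with $M$ and $M^2$ elements. We identify $K$ with~$F^2$, and we fix a bijection between the ranks and the elements of~$F$. For a rank~$\alpha$ and $s\leq k$, let $h(\alpha,s)\in F$ correspond to the rank $\langle\alpha_0,\ldots,\alpha_{s-1},0,\ldots,0\rangle$. Distinct ranks will then satisfy
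\begin{equation}\label{eq:prefix}
h(\alpha,s)=h(\beta,s)\quad\Leftrightarrow\quad s\leq j(\alpha,\beta).
\end{equation}

\begin{definition}
Consider a rank~$\alpha$ and a position $s<k$. To obtain the schedule $\eta^{\alpha,s}$ of length~$2b$ on~$K$, take $\delta_{\alpha_s}$ and refine its non-blank entry by the schedule $\lambda_{h(\alpha,k)}$ on $F^2=K$. To obtain the schedule $\theta^{\alpha,s}$ of length~$4b$ on~$K^2$, take the schedule $\lambda_{h(\alpha,s)}$ on~$K^2$ and refine both entries by~$\eta^{\alpha,s}$. Finally, put
\begin{equation*}
\theta^\alpha:=\theta^{\alpha,0}\times\cdots\times\theta^{\alpha,k-1},
\end{equation*}
which is a schedule of length~$4b$ on~$K^{2k}$.
\end{definition}

The set $K^{2k}$ has $M^{4k}$ elements. So the following bound beats the square root by a factor~$M^2$, even though the length of our schedules does not depend on~$k$. Everything else rests on this gain.

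\begin{proposition}\label{prop:gain}
For ranks $\beta\prec\alpha$ we have $N(\theta^\alpha,\theta^\beta)\leq M^{2k-2}$.
\end{proposition}
\begin{proof}
Put $j:=j(\alpha,\beta)<k$ and $N_s:=N(\theta^{\alpha,s},\theta^{\beta,s})$. In view of Lemma~\ref{lem:calc}(a), it suffices to show $N_j\leq1$ and $N_s\leq M^2$ for $s\neq j$.

For $s>j$ we have $h(\alpha,s)\neq h(\beta,s)$ by~(\ref{eq:prefix}). Lemmas~\ref{lem:calc}(b) and~\ref{lem:basic} thus yield
\begin{equation*}
N_s\leq N\big(\lambda_{h(\alpha,s)},\lambda_{h(\beta,s)}\big)\leq|K|=M^2.
\end{equation*}
For $s\leq j$, the schedules $\theta^{\alpha,s}$ and $\theta^{\beta,s}$ are refinements of one and the same schedule, again by~(\ref{eq:prefix}). Hence Lemma~\ref{lem:calc}(c) gives
\begin{equation*}
N_s\leq N\big(\eta^{\alpha,s},\eta^{\beta,s}\big)^2.
\end{equation*}
If we have $s<j$, then $\eta^{\alpha,s}$ and $\eta^{\beta,s}$ refine the same schedule $\delta_{\alpha_s}=\delta_{\beta_s}$. Since $h(\alpha,k)$ and $h(\beta,k)$ are distinct, Lemmas~\ref{lem:calc}(c) and~\ref{lem:basic} yield $N(\eta^{\alpha,s},\eta^{\beta,s})\leq|F|=M$. In the remaining case $s=j$ we have $\beta_j<\alpha_j$. Here Lemmas~\ref{lem:calc}(b) and~\ref{lem:basic} show $N(\eta^{\alpha,j},\eta^{\beta,j})\leq N(\delta_{\alpha_j},\delta_{\beta_j})\leq1$.
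\end{proof}

There are too few ranks to distinguish all neighbours. To deal with neighbours of equal rank, we refine our schedules once more, now according to a given colouring with values $w<m$. It is important that this is done for the product $\theta^\alpha$ as a whole, since a separate loss in each of its $k$ factors would outweigh the gain.

Fix an integer $d\geq1$ with $m\leq M^{d/2}$. For every finite field~$L$ with at least $\sqrt M$ elements, we can then fix distinct polynomials $P^L_0,\ldots,P^L_{m-1}$ over~$L$ that vanish at zero and have degree at most~$d$. Also fix a finite field~$E$ with $|E|\geq\sqrt M$, which will only serve to adjust the number of colours.

Let us describe the entries of~$\theta^\alpha$. Each position $t<4b$ can be uniquely written as $t=2bi+2e+i'$ with $i,i'\in\{0,1\}$ and $e<b$. The entry $\theta^{\alpha,s}_t$ lies in~$F$ if we have $\alpha_s=e$ and is blank otherwise. So $\theta^\alpha_t$ takes values in a set $Z^\alpha_t$ of size $M^p$, where $p$ counts the $s<k$ with $\alpha_s=e$. In particular, we have
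\begin{equation}\label{eq:sizes}
\prod_{t<4b}|Z^\alpha_t|=M^{4k},
\end{equation}
and at most $4\mu$ factors are different from one, for $\mu:=\min(b,k)$. Whenever we have $|Z^\alpha_t|>1$, we identify $Z^\alpha_t$ with $L^2$ for a field~$L$ with $M^{p/2}\geq\sqrt M$ elements. This identification may depend on $\alpha$ and~$t$, but on nothing else.

\begin{definition}
Consider a rank~$\alpha$ and a number $w<m$. Refine~$\theta^\alpha$ to a schedule of length~$8b$, using $\lambda_P$ with $P=P^L_w$ on each set $Z^\alpha_t=L^2$ and two blanks when $Z^\alpha_t$ is a singleton. Also, extend the schedule $\lambda_P$ with $P=P^E_w$ on~$E^2$ to length~$8b$, by appending blanks. Let $\sigma^{\alpha,w}$ be the product of these two schedules. Its domain is the set $C:=K^{2k}\times E^2$, which has $q:=(M^{2k}\cdot|E|)^2$ elements.
\end{definition}

The gain from Proposition~\ref{prop:gain} survives, while equal ranks lead to a moderate loss.

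\begin{lemma}\label{lem:final}
For distinct $w,w'<m$ we have
\begin{equation*}
N\big(\sigma^{\alpha,w},\sigma^{\beta,w'}\big)\leq\begin{cases}
d\cdot M^{-2}\cdot\sqrt q & \text{if }\beta\prec\alpha,\\
d^{4\mu+1}\cdot\sqrt q & \text{if }\beta=\alpha.
\end{cases}
\end{equation*}
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:calc}(a). The factor on $E^2$ contributes at most $d\cdot|E|$, by Lemma~\ref{lem:basic}. For $\beta\prec\alpha$, the factor on $K^{2k}$ contributes at most $M^{2k-2}$, by Lemma~\ref{lem:calc}(b) and Proposition~\ref{prop:gain}. For $\beta=\alpha$, we are concerned with two refinements of~$\theta^\alpha$, so that Lemma~\ref{lem:calc}(c) applies. By Lemma~\ref{lem:basic}, each position~$t$ with $|Z^\alpha_t|>1$ contributes at most $d\cdot|Z^\alpha_t|^{1/2}$. Together with~(\ref{eq:sizes}), this yields the bound $d^{4\mu}\cdot M^{2k}$ for the factor on~$K^{2k}$.
\end{proof}

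It remains to assign ranks in such a way that few neighbours are tied.

\begin{theorem}\label{thm:main}
Let $b\geq2$ be a power of two, let $k\geq2$ be even, and put $M:=b^k$ and $\mu:=\min(b,k)$. Assume that we have $M^{2k+1}\leq\Delta$, and that $m\leq M^{d/2}$ holds for an integer $d\geq1$. In any graph with degrees at most~$\Delta$, it takes at most $8b+1$ rounds to transform a given $m$-colouring into a $q$-colouring with
\begin{equation*}
q<16\cdot d^{8\mu+4}\cdot\frac{\Delta^2}{M}.
\end{equation*}
\end{theorem}
\begin{proof}
Put $R:=2d^{4\mu+2}\Delta/\sqrt M$. By the assumption on~$\Delta$ we have $R/M^{2k}\geq\sqrt M$. Choose the field~$E$ so that its size is the power of two with $R\leq M^{2k}\cdot|E|<2R$. We then have $|E|\geq\sqrt M$, as required above, as well as $R\leq\sqrt q<2R$. The second inequality is the desired bound on~$q$.

Let $w(u)<m$ denote the given colour of~$u$. In the first round, each vertex learns the colours of its neighbours. Take a field $L$ with $\sqrt M$ elements, fix a bijection between $L^2$ and the set of ranks, and abbreviate $P_u:=P^L_{w(u)}$. For adjacent $u$ and~$v$, the polynomials $P_u$ and $P_v$ are distinct, so that they agree in at most $d$ points. By averaging, $u$ finds an $x_u\in L$ such that $P_v(x_u)=P_u(x_u)$ holds for at most $d\Delta/\sqrt M$ neighbours~$v$. It adopts the rank $\alpha(u)$ that corresponds to $(x_u,P_u(x_u))$. Since $\alpha(v)=\alpha(u)$ entails $P_v(x_u)=P_u(x_u)$, at most $d\Delta/\sqrt M$ neighbours of~$u$ have the same rank as~$u$. The ranks are exchanged in the second round.

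Now put $\sigma^u:=\sigma^{\alpha(u),w(u)}$. Let $\out(u)$ consist of the neighbours~$v$ that satisfy $\alpha(v)\prec\alpha(u)$ or $\alpha(v)=\alpha(u)$. As $\prec$ is a linear order, we have $v\in\out(u)$ or $u\in\out(v)$ for each edge~$uv$. By Lemma~\ref{lem:final} we get
\begin{equation*}
\sum_{v\in\out(u)}N(\sigma^u,\sigma^v)\leq\left(\Delta\cdot\frac{d}{M^2}+\frac{d\Delta}{\sqrt M}\cdot d^{4\mu+1}\right)\cdot\sqrt q<R\cdot\sqrt q\leq q.
\end{equation*}
Hence Lemma~\ref{lem:alg} yields a $q$-colouring after $8b-1$ further rounds.
\end{proof}

In each round of this algorithm, a vertex sends one message of $O(\log m+\log q)$ bits to all of its neighbours. The sum in~(\ref{eq:inv}) counts neighbours separately even when they have sent identical messages, which is not possible in the weak model of~\cite{hkms}.

The results from the introduction are now a matter of choosing parameters.

\begin{corollary}
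The following hold for deterministic algorithms in the $\local$ model.
\begin{enumerate}[label=(\alph*)]
\item For any constant $c>0$, a colouring with $O(\Delta^2/2^{c\sqrt{\log\Delta}})$ colours can be computed in $\log^*n+O(1)$ rounds. When $\Delta$ is large, seventeen rounds reduce any $\Delta^3$-colouring to one with at most $\Delta^2/2^{0.7\sqrt{\log\Delta}}$ colours.
\item There is a constant $c>0$ such that a colouring with $O(\Delta^2/2^{c\sqrt{\log\Delta\log T}})$ colours can be computed in $\log^*n+O(T)$ rounds, whenever $2\leq T\leq\Delta^{1/10}$.
\end{enumerate}
\end{corollary}
\begin{proof}
We begin with Linial's algorithm, which settles both claims for bounded~$\Delta$. So we may assume that $\Delta$ is large and that we are given an $m$-colouring with $m\leq\Delta^3$. For a power of two~$b$ with $2\leq b\leq\Delta^{1/10}$, put $A:=\log\Delta/\log b\geq10$. Let $k\geq2$ be the largest even number with $k(2k+1)\leq A$. Then $M=b^k$ satisfies $M^{2k+1}\leq\Delta$. Since $k$ is maximal, we have $A<(k+2)(2k+5)\leq9k^2$, which yields
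\begin{equation}\label{eq:M}
k=\sqrt{A/2}-O(1)\quad\text{and}\quad\log M=k\log b\geq\tfrac13\sqrt{\log\Delta\log b}.
\end{equation}
In view of $M\geq4$, we can apply Theorem~\ref{thm:main} with $d:=\lceil3\log\Delta\rceil$.

(a) Fix a power of two $b\geq2$ with $\log b>2c^2$. By the first part of~(\ref{eq:M}) we have $\log M=(1-o(1))\sqrt{\log\Delta\log b/2}$, while $16d^{8\mu+4}\leq16d^{8b+4}$ is bounded by a polynomial in $\log\Delta$. For large~$\Delta$ we thus get $q\leq\Delta^2/2^{c\sqrt{\log\Delta}}$ after $8b+1$ rounds. For $c=0.7$ we can take $b=2$.

(b) Call~$b$ admissible if we have $b\leq(\log\Delta)^{1/4}$ or $b\geq d^{20}$. We claim that this entails $d^{8\mu+4}\leq\sqrt M$. In the first case, we have $(8b+4)\log d=o(\sqrt{\log\Delta})$, so that the claim follows from~(\ref{eq:M}). In the second case, we get $d^{8k+4}\leq d^{10k}\leq b^{k/2}$. For admissible~$b$, the theorem will thus produce fewer than $16\Delta^2/\sqrt M$ colours. Let $b$ be the largest admissible power of two with $b\leq T$. If we have $T\geq2d^{20}$, we get $b>T/2$. Otherwise we have $\log T=O(\log\log\Delta)$, as well as $b\geq2$ and $b>\min(T,(\log\Delta)^{1/4})/2$. In both cases we obtain $\log b=\Omega(\log T)$, and~(\ref{eq:M}) completes the proof.
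\end{proof}

\end{document}
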